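# Exact persistence of the Airy₁ and Airy₂ processes at every level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact large-$L$ asymptotics of the probability that the Airy₁ or Airy₂ process stays below a level $c$ on $[0,L]$, for every real $c$. For Airy₁ the decay rate was known only for $c\ge 3/2$. We prove a formula valid for all $c$ and $L$. It confirms the analytic continuation proposed by Ferrari and Liu, and it gives the prefactor and the first correction. For Airy₂ we compute the rate and show that the expected purely exponential form fails at every level: there is an additional power of $L$. We compute its exponent and the multiplicative constant.

## 1. Introduction

The stationary processes $\mathcal A_1$ and $\mathcal A_2$ describe flat and curved interfaces in the KPZ class. Put
$$P_j(c,L)=\mathbb P\big(\mathcal A_j(t)\le c\ \text{ for all } t\in[0,L]\big),\qquad j=1,2 .$$

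### 1.1 Previous results

Takeuchi and Sano [TS] measured the decay of $P_j$ in liquid crystal turbulence. They took $c$ to be the mean of the process, which is $-0.6033$ for $\mathcal A_1$ and $-1.7711$ for $\mathcal A_2$. Ferrari and Frings [FF] wrote $P_j$ as explicit Fredholm determinants, using [CQR, QR]. They posited
$$P_j(c,L)\simeq C_j(c)\,e^{-\kappa_j(c)L}\tag{1.1}$$
and estimated $\kappa_1$ numerically.

Ferrari and Liu [FL] proved that $\lim_L L^{-1}\log P_1$ exists for all $c$. For $c\ge3/2$ they proved (1.1) for $j=1$, with rate
$$\kappa_{\rm FL}(c)=-2\sum_{n\ge1}n^{-5/3}\operatorname{Ai}'(2n^{2/3}c).\tag{1.2}$$
They continued this function analytically from $c>0$ to $\mathbb R$, and gave numerical evidence that the continuation is the true rate. Prolhac [Pr] observed that the same function occurs in periodic TASEP.

For $\mathcal A_2$, to our knowledge, the rate was not known at any level. The almost sure growth of the maxima of both processes is known [Pu, BB]. Chen and Pu [CP] proved a Gumbel law for the maximum of $\mathcal A_1$.

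### 1.2 New results

For $c\in\mathbb R$ and $n\ge1$, let $k_n$ be the unique positive solution of $k^3+6ck=6\pi n$. Then $z_n=-k_n^2$ is a root of
$$q_n(z)=z(z-6c)^2+(6\pi n)^2 .$$
Call the other two roots $y_n^\pm$, and let $\mathcal Y$ consist of $6c$ and all the $y_n^\pm$. With $\zeta$ the Riemann zeta function, set
$$\omega_n=(6\pi n)^{2/3},\qquad \lambda=(6\pi)^{-2/3}\zeta(\tfrac23),\qquad v(z)=\frac{4z}{z-2c},$$
$$\ell(z)=e^{\lambda z}\prod_{n\ge1}\Big(1-\frac z{z_n}\Big)e^{-z/\omega_n},\qquad \ell_n(z)=\frac{\ell(z)}{\ell'(z_n)(z-z_n)} .$$
Define
$$\kappa_1(c)=-(6\pi)^{2/3}\zeta(-\tfrac23)-2c-4\lambda c^2-\sum_{n\ge1}\Big(k_n^2-\omega_n+4c-\frac{4c^2}{\omega_n}\Big),\tag{1.3}$$
$$C_1(c)=\exp\int_c^\infty\frac{\kappa_1'(x)\,(\kappa_1'(x)+2)}{8x}\,dx,\tag{1.4}$$
$$\mathcal K_{ij}=\frac{e^{L(z_i+z_j)/2}}{\sqrt{v(z_i)v(z_j)}}\sum_{y\in\mathcal Y}v(y)\,e^{-Ly}\,\ell_i(y)\,\ell_j(y),\qquad i,j\ge 1 .\tag{1.5}$$
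Thus $\kappa_1$ is the zeta-regularized sum $-\sum k_n^2$. At the isolated values of $c$ for which $2c\in\mathcal Y$, formula (1.5) is defined by continuity.

**Theorem 1 (Airy₁).** For all $c\in\mathbb R$ and $L>0$,
$$P_1(c,L)=C_1(c)\,e^{-\kappa_1(c)L}\,\det(I+\mathcal K)_{\ell^2(\mathbb N)} .\tag{1.6}$$
The functions $\kappa_1$ and $\log C_1$ are real-analytic on $\mathbb R$, and $\kappa_1=\kappa_{\rm FL}$ on $[0,\infty)$. For each $c$, as $L\to\infty$,
$$\det(I+\mathcal K)=1+\Big(\frac{6\,\ell_1(6c)^2}{v(z_1)}+o(1)\Big)e^{-6\pi L/k_1},\tag{1.7}$$
and the constant $6\ell_1(6c)^2/v(z_1)$ is strictly positive.

In particular, the decay rate is the analytic continuation of (1.2) at every level.

For the Airy₂ process, put
$$\rho(x)=\frac1{\pi^2\big(\operatorname{Ai}(x)^2+\operatorname{Bi}(x)^2\big)},\qquad \nu(c)=\int_c^\infty\rho(x)\,dx,\qquad \kappa_2(c)=\int_c^\infty\nu(x)\,dx .$$
With $G$ the Barnes function, put
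$$C_2(c)=\frac{G(1+\nu(c))^2}{(2\pi)^{\nu(c)}}\exp\Big(\iint_{(c,\infty)^2}\rho(x)\rho(y)\log\frac{|x-y|}{(x-c)(y-c)}\,dx\,dy-\int_c^\infty\rho(x)\log\frac{\rho(x)}{\rho(c)}\,dx\Big).$$

**Theorem 2 (Airy₂).** Let $c_0\in\mathbb R$. As $L\to\infty$, uniformly in $c\ge c_0$,
$$P_2(c,L)=C_2(c)\;L^{-\nu(c)^2}\;e^{-\kappa_2(c)L}\,\Big(1+O\Big(\frac{\log^3L}{L}\Big)\Big).$$

Since $\nu>0$, the form (1.1) fails for $\mathcal A_2$ at every level.

**Corollary 3.** Let $a_L$ solve $L\kappa_2(a_L)=1$. Then for every $x\in\mathbb R$,
$$\mathbb P\Big(2\sqrt{a_L}\,\big(\max_{[0,L]}\mathcal A_2-a_L\big)\le x\Big)\to e^{-e^{-x}}\qquad(L\to\infty).$$

The following approximate values are for comparison only and play no role in the proofs.

| Quantity | From the formulas | Earlier estimate |
|---|---|---|
| $\kappa_1(-0.6)$ | 2.879 | 2.879 (numerics [FF]) |
| $\kappa_1(-1)$ | 4.86 | 4.858 (numerics [FF]) |
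| $C_1(0)$ | 0.73 | 0.733 (numerics [FF]) |
| $\kappa_1(-0.6033)$ | 2.89 | 3.2(5) (experiment [TS], rescaled as in [FF]) |
| $\kappa_2(-1.7711)$ | 0.85 | 0.87(6) (experiment [TS]) |

We do not treat the probability of staying above a level.

### 1.3 Method

Both proofs decompose the known kernel according to the first hitting time of the barrier. This produces an integrable kernel in the sense of [IIKS].

For $\mathcal A_1$ we then prove an identity of Borodin–Okounkov type [BO], by operator algebra in the spirit of [BW]. Related formulas for generalized sine kernels appear in [Sl, GZ]. Because the identity is exact, it can be continued in $c$ at fixed $L$.

For $\mathcal A_2$ we use the Deift–Zhou method [De], with a confluent hypergeometric parametrix whose parameter varies, as in [KKMST]. The power of $L$ is an instance of Anderson's orthogonality catastrophe [An], with $\pi\nu$ the phase shift caused by the barrier.

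Throughout, $B$ is Brownian motion with generator $\partial_x^2$, and $\tau$ is its hitting time of $0$. Under $\mathbb P_x$ the density of $\tau$ is
$$h_0(x,t)=|x|(4\pi t^3)^{-1/2}e^{-x^2/4t}.$$
Standard facts on special functions are taken from [DLMF].

## 2. An integrable kernel for Airy₁

After a shift by $c$, [QR, Theorem 4] says that $P_1(c,L)$ is the Fredholm series $\det(I-K)$ on $\mathbb R$, where
$$K(x,y)=\operatorname{Ai}(x+y+2c)-\mathbf 1_{x<0}\,\mathbb E_x\big[e^{-2L^3/3-L(B_L+y+2c)}\operatorname{Ai}(B_L+y+2c+L^2);\ \tau>L\big].$$
Let $\Gamma=1+i\mathbb R$, oriented upwards. Write $w=\sqrt z$ for the principal branch, and put
$$p=w\Big(c-\frac z6\Big),\qquad \phi=e^{-2p}=e^{w^3/3-2cw},\qquad g=2we^{Lz},$$
$$m(z)=\frac1{\sqrt{\pi L}}-we^{Lz}\operatorname{erfc}(w\sqrt L)=\frac1\pi\int_{\mathbb R}\frac{k^2e^{-Lk^2}}{k^2+z}\,dk .\tag{2.1}$$
On $\Gamma$ we have $\phi=O(e^{-|w|^3/5})$, locally uniformly in $c\in\mathbb C$.

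**Lemma 2.1.** For every real $c$, $P_1(c,L)$ is the Fredholm series $\det(I-\hat K)$ on $(\Gamma,dz/2\pi i)$, where
$$\hat K(z,z')=\frac{F(z)-F(z')}{z-z'}\,\frac{\phi(z')}{g(z')},\qquad F=g+m .$$
In particular, $P_1(\cdot,L)$ extends to an entire function.

*Proof.* Write both Airy functions in $K$ as contour integrals over $\{w:z\in\Gamma\}$. Optional stopping for the martingale $e^{-wB_t-zt}$ gives
$$K(x,y)=\frac1{2\pi i}\int\phi\,U_w(x)e^{-wy}\,dw,\qquad U_w(x)=\begin{cases}e^{-wx},&x\ge0,\\ \int_0^Lh_0(x,t)e^{-tz}\,dt,&x<0.\end{cases}$$
Next,
$$\int_{\mathbb R}e^{-wx}U_{w'}(x)\,dx=\frac1{w+w'}+\int_0^LF_t(z)e^{-tz'}\,dt,\tag{2.2}$$
where
$$F_t(z)=\int_0^\infty e^{wx}h_0(x,t)\,dx=\frac1{\sqrt{\pi t}}+we^{tz}\big(1+\operatorname{erf}(w\sqrt t)\big).$$
With absolute values inside, the left side of (2.2) is $O(e^{(L+1)|w|^2})$. The decay of $\phi$ therefore lets us apply Fubini's theorem in every term of the Fredholm series. This replaces $K$ by the kernel (2.2), with measure $\phi\,dw'/2\pi i$.

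We have $\partial_tF_t=zF_t-\frac12(\pi t^3)^{-1/2}$, and hence
$$\partial_t\Big[e^{-tz'}\frac{F_t(z)-F_t(z')}{z-z'}\Big]=e^{-tz'}F_t(z).$$
The bracket tends to $1/(w+w')$ as $t\downarrow0$, so (2.2) equals the bracket at $t=L$. Since $F_L=F$ and $dw'=dz'/2w'$, this gives $\hat K$.

Finally, $|F'|\le C|z|^{1/2}$ on $\Gamma$, so
$$|\hat K(z,z')|\le C|zz'|^{1/2}|\phi(z')|.\tag{2.3}$$
By Hadamard's inequality the series converges locally uniformly in $c\in\mathbb C$. ∎

## 3. A determinant identity

In $L^2(\Gamma)$, let $\Pi$ and $Q=I-\Pi$ be the projections onto the Hardy spaces of the half-planes to the left and to the right of $\Gamma$. Functions act by multiplication. We use three standard facts.

* If $f_-$ is bounded and analytic on the left, and $f_+$ on the right, then $Qf_-\Pi=0=\Pi f_+Q$.
* The commutator $[\Pi,f]$ has kernel $\frac{f(z)-f(z')}{z-z'}$ with respect to $dz'/2\pi i$.
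* If $f$ is a Schwartz function, then $Qf\Pi$ and $\Pi fQ$ are trace class and depend continuously on $f$.

**Proposition 3.1.** Let $\phi$ be a Schwartz function on $\Gamma$ with $\sup|\phi|<1$. Let $g$ be smooth, with $g$, $1/g$ and all derivatives of $g$ bounded. Let $m$ be bounded and analytic on the right, with $Qm\Pi$ trace class. Put
$$a=1-\phi,\quad u=\log a,\quad u_-=\Pi u,\quad u_+=Qu,\quad a_\pm=e^{u_\pm},$$
$$b=a_-^2\Big(\frac{g\phi}a-m\Big),\qquad \tilde b=\frac{a_+^2\,\phi}{g\,a}.$$
Then
$$\det\Big(I-[\Pi,g+m]\frac\phi g\Big)=\exp\Big(\frac1{2\pi i}\int_\Gamma\Big(u_+u_-'+u\frac{g'}g\Big)dz\Big)\,\det\big(I-\Pi\tilde bQb\Pi\big).\tag{3.1}$$

*Proof.* Put $\mu=\phi/g$ and $\beta=g\phi/a-m$. For Schwartz $f$, the operator $[\Pi,g]f=[\Pi,gf]-g[\Pi,f]$ is trace class. So is $Q\beta\Pi$. The operator on the left of (3.1) is
$$A=I-\Pi\phi+g\Pi\mu+Qm\Pi\mu .$$
Define
$$A_0=(I-\Pi\phi)\,a^{-1}g\,(I-Q\phi)\,g^{-1}.$$
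We have $g(I-Q\phi)g^{-1}=a+g\Pi\mu$ and $(I-\Pi\phi)a^{-1}=I+Q\phi/a$. Therefore
$$A_0=I-\Pi\phi+g\Pi\mu+Q(g\phi/a)\Pi\mu,\qquad A=A_0-Q\beta\Pi\mu .\tag{3.2}$$

*The determinant of $A_0$.* Write $A_0=A_1A_2$ with
$$A_1=(I-\Pi\phi)a^{-1}(I-Q\phi),\qquad A_2=(I-Q\phi)^{-1}(I-gQ\phi g^{-1}).$$
By (3.2) with $g=1$, we have $A_1=I+Q(\phi/a)\Pi\phi$. Writing $T(f)=QfQ$ on the range of $Q$, we get
$$\det A_1=\det T(a^{-1})T(a)=\det\big(e^{-T(u_-)}e^{-T(u_+)}e^{T(u_-)}e^{T(u_+)}\big).$$
The Helton–Howe–Pincus formula states that $\det(e^{-X}e^{-Y}e^Xe^Y)=e^{\operatorname{Tr}[X,Y]}$ for bounded $X,Y$ with trace class commutator. Here
$$[T(u_-),T(u_+)]=Qu_+\Pi u_-Q .$$
Its trace is $\operatorname{Tr}(u_+[\Pi,u_-])=\frac1{2\pi i}\int u_+u_-'\,dz$.

For $A_2$, replace $\phi$ by $t\phi$ and differentiate $\log\det$ in $t\in[0,1]$. This gives
$$\log\det A_2=-\sum_{n\ge1}\frac1n\operatorname{Tr}\big(g(Q\phi)^ng^{-1}-(Q\phi)^n\big).$$
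Since $(Q\phi)^n-Q\phi^n$ is trace class, we may replace $(Q\phi)^n$ by $Q\phi^n$ in both terms. The $n$th trace is then
$$\operatorname{Tr}\big([\Pi,g]g^{-1}\phi^n\big)=\frac1{2\pi i}\int\frac{g'}g\phi^n\,dz .$$
So $\det A_0$ is the exponential factor in (3.1).

*The remaining factor.* We have
$$\Pi(I-\phi Q)^{-1}=a_-\Pi a_-^{-1},\qquad (I-\Pi\phi)^{-1}Q=a_-^{-1}Qa_- .$$
To check these, multiply the first on the right by $I-\phi Q=\Pi+aQ$, and the second on the left by $I-\Pi\phi=Q+\Pi a$. Consequently
$$\Pi\mu A_0^{-1}Q=\Pi(I-\phi Q)^{-1}\,\mu a\,(I-\Pi\phi)^{-1}Q=a_-\Pi\tilde bQa_- .$$
Now use (3.2), cyclicity, $Qa_-Q=Qa_-$ and $\Pi a_-\Pi=a_-\Pi$:
$$\det(A_0^{-1}A)=\det\big(I-a_-\Pi\tilde bQa_-\beta\Pi\big)=\det\big(I-\Pi\tilde bQb\Pi\big).\qquad∎$$

We apply this to the functions of Section 2, with $c\ge1$. For $w=x+iy$ and $z\in\Gamma$,
$$\log|\phi|=x(1-2y^2-6c)/3<0 .$$
By (2.1), $Qm\Pi$ is an absolutely convergent integral of rank-one operators, so it is trace class.

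The function $g$ is unbounded, so we apply (3.1) to $g_\varepsilon=g(1+\varepsilon z)^{-1/2}$ and let $\varepsilon\downarrow0$. The left side converges because (2.3) holds uniformly in $\varepsilon$. The right side converges because $\phi g_\varepsilon^{\pm1}\to\phi g^{\pm1}$ in Schwartz space. We obtain, for $c\ge1$,
$$P_1(c,L)=e^{\gamma(c)-\kappa(c)L}\det\big(I-\Pi\tilde bQb\Pi\big),\tag{3.3}$$
where
$$\kappa=-\frac1{2\pi i}\int_\Gamma u\,dz,\qquad \gamma=\frac1{2\pi i}\int_\Gamma\Big(u_+u_-'+\frac u{2z}\Big)dz .$$

## 4. Proof of Theorem 1

A dot denotes the derivative in $c$.

### Step 1. The roots

We have $q_n'=3(z-2c)(z-6c)$. For real $c$, the polynomial $q_n$ increases on $(-\infty,\min(0,6c)]$, and it is positive at $6c$ and on $[0,\infty)$. So $z_n$ is a simple root, and it is the only real root that is at most $6c$. Nonreal roots have real part $6c-z_n/2$. Thus
$$\dots<z_2<z_1<\min(0,6c),\qquad \operatorname{Re}y_n^\pm>6c,\qquad v(z_n)>0 .\tag{4.1}$$

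Rescale $q_n$ by $\omega_n$ and apply the implicit function theorem. For $c$ in a bounded subset of $\mathbb C$ and $n$ large, the three roots are analytic in $c$, and
$$z_n=-\omega_n+4c-\frac{4c^2}{\omega_n}+O(\omega_n^{-2}),\qquad y_n^\pm=e^{\pm i\pi/3}\omega_n+O(1).\tag{4.2}$$
Hence $\kappa_1$ and $\ell$ are well defined and analytic in $c$ near $\mathbb R$.

Implicit differentiation shows that a simple root $z$ moves with velocity $\dot z=v(z)=4+8c/(z-2c)$. Differentiating (1.3) therefore gives
$$\kappa_1'=-2-8c\,\sigma,\qquad \sigma(c):=\frac{\ell'(2c)}{\ell(2c)}=\lambda+\sum_n\Big(\frac1{2c-z_n}-\frac1{\omega_n}\Big).\tag{4.3}$$
In particular, the integrand of (1.4) equals $-\kappa_1'\sigma$ and is analytic on $\mathbb R$.

### Step 2. The Wiener–Hopf factors

In Steps 2–4 we assume $c\ge1$. The function $s(z)=w^{-1}\sinh p$ is entire, and $a=2we^{-p}s$. The zeros of $s$ are the $z_n$, which lie to the left of $\Gamma$, and the points of $\mathcal Y$, which lie to the right. At each zero,
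$$\phi=1,\qquad \cosh p=\pm1,\qquad s'=-\frac{\cosh p}{v}\neq0 .\tag{4.4}$$

Define
$$\ell_*=\frac s{a_-}\ \text{ left of }\Gamma,\qquad \ell_*=\frac{a_+e^p}{2w}\ \text{ right of }\Gamma .\tag{4.5}$$
The two expressions agree on $\Gamma$. So $\ell_*$ is entire of order at most $3/2$, with simple zeros exactly at the $z_n$. By Hadamard's factorization theorem, $\ell_*=e^{\alpha_0+\alpha_1z}\ell$.

We claim that $\alpha_1=0$. As $x\to+\infty$, (4.5) gives $\ell_*'(x)/\ell_*(x)=-\sqrt x/4+o(1)$. On the other hand, with $\omega_t=(6\pi t)^{2/3}$, we have $\lambda=\lim_N\big(\sum_{n\le N}\omega_n^{-1}-\int_0^N\omega_t^{-1}dt\big)$. Hence
$$\frac{\ell'(x)}{\ell(x)}=\lim_N\Big(\sum_{n\le N}\frac1{x-z_n}-\int_0^N\frac{dt}{\omega_t}\Big)=\int_0^\infty\Big(\frac1{x+\omega_t}-\frac1{\omega_t}\Big)dt+O(x^{-1/2}).$$
Here we replaced $z_n$ by $-\omega_n$, and then the sum by an integral. The last integral equals $-\sqrt x/4$. So $\ell_*$ is a constant multiple of $\ell$.

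By (4.4) and (4.5), for $y\in\mathcal Y$ and $n\ge1$,
$$\ell_*(y)^2=\frac{a_+(y)^2}{4y},\qquad \ell_*'(z_n)^{-2}=v(z_n)^2a_-(z_n)^2 .\tag{4.6}$$
Both expressions are bounded, uniformly in $y$ and $n$.

### Step 3. Residues

Since $\phi/a=\frac12(\coth p-1)$,
$$\tilde b=\frac{a_+^2e^{-Lz}}{4z}\,(w\coth p-w),\qquad b=a_-^2\Big[e^{Lz}\big(w\coth p-w\operatorname{erf}(w\sqrt L)\big)-\frac1{\sqrt{\pi L}}\Big].$$
The bracket is even in $w$, so it has no branch cut. Thus $b$ is meromorphic to the left of $\Gamma$, and $\tilde b$ is meromorphic to the right.

By (4.4), $w\coth p$ has residue $-v$ at each zero of $s$. By (4.6), the residues of $b$ at $z_n$ and of $\tilde b$ at $y$ are
$$r_n=-\frac{e^{Lz_n}}{v(z_n)\,\ell_*'(z_n)^2},\qquad \tilde r_y=-v(y)\,\ell_*(y)^2e^{-Ly}.$$

Consider the curves $|p|=\pi(N+\frac12)$, which are asymptotically circles. On them $\phi/a=O(\min(1,|\phi|))$. So $\tilde b\to0$ uniformly on their right parts. On their left parts $b\to0$ uniformly as well. Indeed $m=O(1/z)$ by the asymptotics of erfc, $\phi$ decays rapidly where $|\arg z|\le3\pi/4$, and $e^{Lz}$ decays exponentially on the rest.

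Closing the contours in the Cauchy integrals gives
$$Qb=\sum_n\frac{r_n}{z-z_n},\qquad \Pi\tilde b=\sum_y\frac{\tilde r_y}{z-y}.$$
Therefore, for $f$ in the range of $\Pi$ and $\tilde f$ in the range of $Q$,
$$Q(bf)=\sum_n\frac{r_nf(z_n)}{z-z_n},\qquad \Pi(\tilde b\tilde f)=\sum_y\frac{\tilde r_y\tilde f(y)}{z-y}.$$
These sums of rank-one operators converge in trace norm. By cyclicity,
$$\det\big(I-\Pi\tilde bQb\Pi\big)=\det\Big(\delta_{ij}+\sum_y\frac{\tilde r_y\,r_j}{(y-z_i)(y-z_j)}\Big)=\det(I+\mathcal K).$$
The last equality holds because the two matrices have the same principal minors.

### Step 4. The rate and the prefactor

From the definition of $p$ we get $\dot u=-vu'$. The point $2c$ lies to the right of $\Gamma$. Put
$$\alpha=u_+'(2c)=-\frac1{2\pi i}\int_\Gamma\frac{u'}{z-2c}\,dz .$$
Then $\dot\kappa=\frac1{2\pi i}\int vu'\,dz=-8c\alpha$. Since $\partial_zp$ vanishes at $2c$, (4.5) gives $\alpha=\frac1{4c}+\sigma$. By (4.3), $\dot\kappa=\kappa_1'$.

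Expanding $u=-\sum\phi^n/n$ and integrating in the variable $w$ shows that $\kappa=\kappa_{\rm FL}$ for $c\ge1$. The series (1.2) is analytic for $c>0$ and continuous at $0$. Hence $\kappa_{\rm FL}-\kappa_1$ is constant on $[0,\infty)$. By the functional equation of $\zeta$,
$$\kappa_{\rm FL}(0)=\frac{2\,\zeta(5/3)}{3^{1/3}\,\Gamma(1/3)}=-(6\pi)^{2/3}\zeta(-\tfrac23)=\kappa_1(0),$$
so the constant is zero.

Splitting $\dot u=-vu'$ into its two Hardy components gives
$$\dot u_\pm=-vu_\pm'\pm\frac{8c\alpha}{z-2c}.$$
After an integration by parts,
$$\dot\gamma=\frac1{2\pi i}\int\Big(\dot u_+u_-'-u_+'\dot u_-+\frac{\dot u}{2z}\Big)dz=\frac{8c\alpha-2}{2\pi i}\int\frac{u'\,dz}{z-2c}=2\alpha-8c\alpha^2=-\frac{\kappa_1'(\kappa_1'+2)}{8c}.$$
As $c\to\infty$, $u\to0$ in Schwartz space, so $\gamma\to0$. Thus $e^\gamma=C_1$. Together with (3.3) and Step 3, this proves (1.6) for $c\ge1$.

### Step 5. Continuation in $c$

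Fix $L>0$ and a compact real interval containing $[1,2]$. Let $\Omega$ be a thin open rectangle around it. By Step 1 we may assume that the $z_n$, $\sigma$ and $v(z_n)^{\pm1/2}$ are analytic near $\overline\Omega$, and that the $z_n$ are nonzero there. We may also assume that the $y_n^\pm$ are analytic there for all $n$ larger than some $N$.

Let $y\ne z_j$ be any root moving with velocity $v(y)$. Then
$$\frac d{dc}\log\Big(1-\frac y{z_j}\Big)=\frac{v(z_j)-v(y)}{z_j-y}-\frac{v(z_j)}{z_j}=\frac{v(y)}{2c-z_j}.$$
Summing over $j$ in the product for $\ell$ gives
$$\frac d{dc}\log\ell(y_n^\pm)=v(y_n^\pm)\,\sigma\quad(n>N),\qquad \frac d{dc}\log\big(z_n\ell'(z_n)\big)=v(z_n)\Big(\sigma-\frac1{2c-z_n}\Big)\quad(n\ge1).$$
The right sides are bounded uniformly in $n$ and $c\in\Omega$. Integrate from $c=1$, where (4.6) applies. It follows that $\ell(y_n^\pm)$ for $n>N$, and $1/\ell'(z_n)$ for $n\ge1$, are uniformly bounded on $\Omega$.

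Consequently the functions $\ell_i$ are bounded, uniformly in $i$ and $c\in\Omega$, at the points $y_n^\pm$ with $n>N$. By the maximum principle they are also uniformly bounded on every compact set.

Put $H=e^{-Lz}\ell_i\ell_j$. The point $6c$ contributes $6H(6c)$ to the sum in (1.5). For $n\le N$, the pair $y_n^\pm$ contributes
$$\frac1{2\pi i}\oint\frac{12z(z-6c)\,H(z)}{q_n(z)}\,dz,\tag{4.7}$$
where the contour surrounds $y_n^\pm$ but not $z_n$. This equals the integral over a fixed large circle minus $v(z_n)H(z_n)$. So it is analytic and uniformly bounded on $\Omega$, even where the two roots collide.

Hence each $\mathcal K_{ij}$ is analytic on $\Omega$, with $|\mathcal K_{ij}|\le Ce^{-L(\omega_i+\omega_j)/2}$. So $\det(I+\mathcal K)$ is analytic on $\Omega$. By Lemma 2.1 and the identity theorem, (1.6) holds for every real $c$.

Finally, fix $c\in\mathbb R$. By (4.1) and (4.2), there is $\delta>0$ such that all the $y_n^\pm$ and suitable contours in (4.7) lie in $\operatorname{Re}z>6c+\delta$. For $L\ge1$, uniformly in $i$ and $j$,
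$$\mathcal K_{ij}=\frac{e^{L(z_i+z_j)/2-6cL}}{\sqrt{v(z_i)v(z_j)}}\Big(6\,\ell_i(6c)\ell_j(6c)+O(e^{-\delta L})\Big).$$
Since $6c-z_1=6\pi/k_1$ and $\ell(6c)\ne0$, (1.7) follows. ∎

## 5. An integrable kernel for Airy₂

The auxiliary notation of Sections 2–4 is no longer in force. Put
$$W(z)=\operatorname{Bi}(z)-i\operatorname{Ai}(z)=2e^{-i\pi/6}\operatorname{Ai}(e^{-2\pi i/3}z).$$
The Wronskian identity $\operatorname{Ai}\operatorname{Bi}'-\operatorname{Ai}'\operatorname{Bi}=1/\pi$ gives, on $\mathbb R$,
$$\operatorname{Bi}\pm i\operatorname{Ai}=\frac{e^{\pm i\pi\nu}}{\pi\sqrt\rho}.\tag{5.1}$$
The zeros of $\operatorname{Ai}^2+\operatorname{Bi}^2$ lie on the rays $\arg z=\pm\pi/3$ and have modulus greater than $2.3$. So $\log\rho$ and $\nu$ are analytic in $|\operatorname{Im}z|\le1$. In this strip,
$$\rho(z)\sim\pi^{-1}z^{1/2}e^{-\frac43z^{3/2}}\qquad(\operatorname{Re}z\to+\infty).\tag{5.2}$$
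Also $\rho(x)\sim\pi^{-1}|x|^{1/2}$ as $x\to-\infty$.

We use two published results. The first is [CQR, Theorem 2]:
$$P_2(c,L)=\det\big(I-K_{\rm Ai}+\Lambda e^{LH}K_{\rm Ai}\big)_{L^2(\mathbb R)}.\tag{5.3}$$
Here $K_{\rm Ai}$ is the Airy kernel, and $e^{LH}K_{\rm Ai}$ has kernel $\int_0^\infty e^{-Ls}\operatorname{Ai}(x+s)\operatorname{Ai}(y+s)\,ds$. In Feynman–Kac form,
$$\Lambda f(x)=\mathbb E_x\big[e^{-\int_0^LB}f(B_L);\ B<c\text{ on }[0,L]\big].$$

For the second, let $\xi<0$ and define
$$h(\xi,t)=h_0(\xi,t)\,\mathbb E_\xi\big[e^{-\int_0^tB}\,\big|\,\tau=t\big].$$
By Girsanov's theorem, $e^{-t^3/3}h(\xi,t)$ is the density of the first zero of $B_t+t^2$. Martin-Löf's formula [ML] for this density reads
$$h(\xi,t)=\int_{\mathbb R}e^{ts}\rho(s)\psi_s(\xi)\,ds,\qquad \psi_s(\xi)=\pi\big(\operatorname{Bi}(s)\operatorname{Ai}(s+\xi)-\operatorname{Ai}(s)\operatorname{Bi}(s+\xi)\big).\tag{5.4}$$

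Given $\tau=t$, the path $-B$ is a three-dimensional Bessel bridge. It therefore lies between $0$ and $|\xi|+\sqrt t\,Z$, where $Z$ has a fixed law with Gaussian tails. Thus
$$h_0\le h\le h_0\,e^{t|\xi|}\,\mathbb E\,e^{t^{3/2}Z}.\tag{5.5}$$
Define
$$\Phi_t(x)=\int_{-\infty}^0\operatorname{Ai}(\xi+x)h(\xi,t)\,d\xi,\qquad S_t(z)=\int_{\mathbb R}\frac{\rho(s)e^{ts}}{s-z}\,ds .$$
From now on, subscripts $\pm$ denote boundary values from above and below the real axis.

**Lemma 5.1.** For real $x$,
$$\Phi_t(x)+\operatorname{Ai}(x)S_{t,\pm}(x)=\sqrt{\rho(x)}\;e^{tx\pm i\pi\nu(x)}.\tag{5.6}$$
Moreover, $P_2(c,L)=\det(I-N)_{L^2(c,\infty)}$, where $N$ is trace class with kernel
$$N(x,y)=e^{-Ly}\,\frac{\Phi_L(x)\operatorname{Ai}(y)-\operatorname{Ai}(x)\Phi_L(y)}{x-y}.\tag{5.7}$$

*Proof.* Let $\operatorname{Im}z>0$. As $\xi\to-\infty$, $W(\xi+z)$ and its derivative decay like $e^{-\operatorname{Im}z\sqrt{|\xi|}}$, up to powers of $|\xi|$. Since $\psi_s(0)=0$ and $\psi_s'(0)=-1$, the Airy equation gives
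$$\int_{-\infty}^0W(\xi+z)\psi_s(\xi)\,d\xi=\frac{W(z)}{z-s}.$$
Also $|\psi_s(\xi)|\le C(1+\rho(s)^{-1/2})$ for $\xi\le0$. So (5.4) and Fubini's theorem yield
$$\int_{-\infty}^0W(\xi+z)h(\xi,t)\,d\xi=-W(z)S_t(z).$$
Let $z\to x\in\mathbb R$, using (5.5), and take imaginary parts. This gives
$$\Phi_t=\pi\rho e^{tx}\operatorname{Bi}-\operatorname{Ai}\operatorname{Re}S_{t,+},$$
which is (5.6) by (5.1).

Now shift the variables in (5.3) by $c$. Apply optional stopping to the martingale $e^{-\int_0^t(B+y)}\operatorname{Ai}(B_t+y)$. The operator $K_{\rm Ai}-\Lambda e^{LH}K_{\rm Ai}$ then factors as $\mathsf U\mathsf V$ through $L^2(c,\infty)$, where
$$\mathsf V(y,\xi)=\operatorname{Ai}(\xi+y),\qquad \mathsf U(\xi,y)=\begin{cases}\operatorname{Ai}(\xi+y),&\xi\ge0,\\ \operatorname{Ai}(y)\int_0^Lh(\xi,t)e^{-ty}\,dt,&\xi<0.\end{cases}$$
The operator $\mathsf V$ is bounded. The first part of $\mathsf U$ is a Hankel operator with a smooth, rapidly decaying kernel. The second part is an integral of rank-one operators of norm $O(t^{-3/4})$, by (5.5). So $\mathsf U$ is trace class, and $P_2=\det(I-N)$ with $N=\mathsf V\mathsf U$. Explicitly,
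$$N(x,y)=K_{\rm Ai}(x,y)+\operatorname{Ai}(y)\int_0^L\Phi_t(x)e^{-ty}\,dt .\tag{5.8}$$

Let $N_t$ be the right side of (5.7) with $L$ replaced by $t$. The quantity $\partial_tS_t-zS_t$ does not depend on $z$. So by (5.6), $\partial_t\Phi_t-x\Phi_t$ equals $\operatorname{Ai}(x)$ times a function of $t$ alone. Hence
$$\partial_tN_t=e^{-ty}\Phi_t(x)\operatorname{Ai}(y).$$

As $t\downarrow0$, the probability measure $|\xi|h_0(\xi,t)\,d\xi$ on $\xi<0$ concentrates at $0$. By (5.5), $\int h\varphi\,d\xi\to-\varphi'(0)$ for every bounded smooth $\varphi$ with $\varphi(0)=0$. Take
$$\varphi(\xi)=\operatorname{Ai}(\xi+x)\operatorname{Ai}(y)-\operatorname{Ai}(x)\operatorname{Ai}(\xi+y).$$
This gives $N_t\to K_{\rm Ai}$ pointwise. Therefore (5.8) equals (5.7). ∎

## 6. Proof of Theorem 2

The kernel $N$ does not depend on $c$. We will estimate $\partial_c\log P_2$ and then integrate. Until Step 5 we assume that $c_0\le c\le\log L$ and $P_2(c,L)>0$. All constants depend only on $c_0$. Write $\sigma_3=\operatorname{diag}(1,-1)$.

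### Step 1. A Riemann–Hilbert problem

We have $N(x,y)=f(x)^Tg(y)/(x-y)$, where
$$f=(\Phi_L,\operatorname{Ai})^T,\qquad g(y)=e^{-Ly}(\operatorname{Ai},-\Phi_L)^T .$$
By (5.6), these functions are smooth and decay rapidly at $+\infty$.

Since $I-N$ is invertible, the theory of integrable operators [IIKS] provides a $2\times2$ matrix function $Y$ with the following properties.

* $Y$ is analytic off $[c,\infty)$, $\det Y=1$, and $Y\to I$ at infinity.
* $Y$ has at most a logarithmic singularity at $c$.
* $Y_+=Y_-(I-2\pi ifg^T)$ on $(c,\infty)$.
* With $\mathsf F=Y_+f$, the operator $(I-N)^{-1}N$ has kernel $e^{-Ly}\det(\mathsf F(x),\mathsf F(y))/(x-y)$.

The derivative of $\log\det(I-N)$ with respect to the endpoint $c$ is this resolvent kernel at $(c,c)$. Thus
$$\partial_c\log P_2=e^{-Lc}\det\big(\mathsf F'(c),\mathsf F(c)\big).\tag{6.1}$$

Let $T=\begin{pmatrix}1&-S_L\\0&1\end{pmatrix}$ and $X=YT$. By (5.6),
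$$T_\pm^{-1}f=\big(\sqrt\rho\,e^{Lx\pm i\pi\nu},\ \operatorname{Ai}\big)^T,\qquad g^TT_+=\big(e^{-Lx}\operatorname{Ai},\ -\sqrt\rho\,e^{i\pi\nu}\big).\tag{6.2}$$
By (5.1), $\pi\sqrt\rho\operatorname{Ai}=\sin\pi\nu$. Multiplying out, we find that $X\to I$ at infinity and $X_+=X_-J$, where
$$J=\begin{pmatrix}1&-2\pi i\rho e^{Lx}\\0&1\end{pmatrix}\quad(x<c),\qquad J=\begin{pmatrix}e^{-2\pi i\nu}&0\\-2\pi i\operatorname{Ai}^2e^{-Lx}&e^{2\pi i\nu}\end{pmatrix}\quad(x>c).\tag{6.3}$$

### Step 2. Parametrices

Let
$$D(z)=\exp\Big(-\int_c^\infty\frac{\nu(s)}{s-z}\,ds\Big),$$
so that $D_+=D_-e^{-2\pi i\nu}$ on $(c,\infty)$. Near $c$ we have $D=(c-z)^{\nu(z)}e^{\eta(z)}$, where
$$\eta(z)=-\int_c^{c+1}\frac{\nu(s)-\nu(z)}{s-z}\,ds-\nu(z)\log(c+1-z)-\int_{c+1}^\infty\frac{\nu(s)}{s-z}\,ds .$$
The function $\eta$ is analytic and uniformly bounded in $|z-c|\le\frac12$. For $z<c$, two integrations by parts give
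$$(\log D)'=-\frac{\nu(c)}{c-z}-\rho(c)\log(c-z)-\int_c^\infty\rho'(s)\log(s-z)\,ds .$$
Subtracting the derivative of $\nu(z)\log(c-z)$ and letting $z\uparrow c$, we get
$$\eta'(c)=\rho(c)-\int_c^\infty\rho'(s)\log(s-c)\,ds .\tag{6.4}$$

Put $\zeta=L(c-z)$. Write $U(a,\zeta)$ and $M(a,\zeta)$ for the confluent hypergeometric functions with second parameter $1$, using the principal branch of $U$. For a parameter $\nu$ with $\operatorname{Re}\nu>-1$, and for $\pm\operatorname{Im}z>0$, define
$$\Psi(\zeta;\nu)=\begin{pmatrix}U(-\nu,\zeta)&e^{\pm i\pi\nu}\,\Gamma(1+\nu)^2\,U(1+\nu,-\zeta)\\[2pt]-\Gamma(\nu)^{-2}\,U(1-\nu,\zeta)&e^{\pm i\pi\nu}\,U(\nu,-\zeta)\end{pmatrix}.$$
This matrix is analytic in $\nu$ and at most logarithmic at $\zeta=0$. Locally uniformly in $\nu$,
$$\Psi=\big(I+O(1/\zeta)\big)\zeta^{\nu\sigma_3}\qquad(\zeta\to\infty).\tag{6.5}$$

The connection formula [DLMF, 13.2.41] reads
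$$e^{\pm i\pi a}M(a,\zeta)=\frac{U(a,\zeta)}{\Gamma(1-a)}-\frac{e^\zeta\,U(1-a,-\zeta)}{\Gamma(a)}\qquad(\pm\operatorname{Im}z>0).$$
Taking $a=-\nu$ and $a=1-\nu$ gives
$$\Psi\begin{pmatrix}e^{\pm i\pi\nu}\\ \pi^{-1}e^\zeta\sin\pi\nu\end{pmatrix}=\begin{pmatrix}\Gamma(1+\nu)\,M(-\nu,\zeta)\\ \Gamma(\nu)^{-1}M(1-\nu,\zeta)\end{pmatrix}.\tag{6.6}$$

The right side of (6.6) is entire in $\zeta$. The first column of $\Psi$ has no jump for $z<c$. The second column is multiplied by $e^{2\pi i\nu}$ across $z>c$. These three facts determine the jumps:
$$\Psi_+=\Psi_-\begin{pmatrix}1&-2\pi ie^{-\zeta}\\0&1\end{pmatrix}\quad(z<c),\qquad \Psi_+=\Psi_-\begin{pmatrix}e^{-2\pi i\nu}&0\\-\frac{2i}\pi e^\zeta\sin^2\pi\nu&e^{2\pi i\nu}\end{pmatrix}\quad(z>c).$$
For integer $\nu$ the first identity follows by continuity. Liouville's theorem then gives $\det\Psi=1$.

In the disc $|z-c|\le r:=1/\log L$, define
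$$\chi(z)=\eta(z)-\nu(z)\log L+\tfrac12\log\rho(z)+\tfrac12Lc,$$
$$\mathsf P(z)=e^{\chi(z)\sigma_3}\,\Psi\big(L(c-z);\nu(z)\big)\,\big(\rho(z)e^{Lc}\big)^{-\sigma_3/2}.$$
For large $L$, the value $\nu(z)$ stays in a fixed compact subset of $\{\operatorname{Re}\nu>-1\}$. Inside the disc, $\mathsf P$ has exactly the jumps (6.3).

By (5.2), $|\chi'|\le C\log L$ in the disc. So $\hat\chi:=\chi-\chi(c)$ is bounded there.

### Step 3. The error

Define
$$E=e^{-\chi(c)\sigma_3}\,X\,\mathsf P^{-1}e^{\chi(c)\sigma_3}\ \text{ in the disc},\qquad E=e^{-\chi(c)\sigma_3}\,X\,D^{-\sigma_3}e^{\chi(c)\sigma_3}\ \text{ outside}.$$
Then $\det E=1$ and $E\to I$ at infinity. Inside the disc $E$ has no jump, and its singularity at $c$ is removable.

By (6.5), the jump of $E$ on the circle is
$$e^{\hat\chi\sigma_3}\big(I+O((Lr)^{-1})\big)e^{-\hat\chi\sigma_3}=I+O((Lr)^{-1}).$$
On the two real rays $|x-c|>r$, the jump is triangular with unit diagonal. Its off-diagonal entry is
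$$-2\pi i\rho\,e^{Lx-2\chi(c)}D^2\quad(x<c),\qquad -2\pi i\operatorname{Ai}^2e^{2\chi(c)-Lx}(D_+D_-)^{-1}\quad(x>c).$$

By (5.2), $|2\chi(c)-Lc|\le C\log^2L$. On the rays, $\big|\log|D_\pm|\big|\le C\log L$, because $\nu$ is bounded, Lipschitz and integrable on $[c_0,\infty)$. Since $L|x-c|\ge L/\log L$, both entries are at most $e^{-L|x-c|/2}$ in modulus for large $L$.

In the variable $(z-c)/r$ the contour is fixed, and the jump is $I+O((Lr)^{-1})$ in $L^1\cap L^\infty$. The small-norm theorem [De, Chapter 7] gives $E=I+O((Lr)^{-1})$ for $|z-c|\le r/2$. By Cauchy's estimate,
$$E(c)=O(1),\qquad E'(c)=O(L^{-1}\log^2L).\tag{6.7}$$

### Step 4. The logarithmic derivative

By (6.2),
$$(\rho e^{Lc})^{-\sigma_3/2}\,T_+^{-1}f=e^{Lx-Lc/2}\big(e^{i\pi\nu},\ \pi^{-1}e^\zeta\sin\pi\nu\big)^T .$$
So (6.6) shows that, for $c<x<c+r$,
$$\mathsf F(x)=e^{Lx-Lc/2}\,e^{\chi(c)\sigma_3}E(x)V(x),\qquad V(x)=\begin{pmatrix}e^{\hat\chi}\,\Gamma(1+\nu)\,M(-\nu,\zeta)\\ e^{-\hat\chi}\,\nu\,\Gamma(1+\nu)^{-1}M(1-\nu,\zeta)\end{pmatrix},$$
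with $\nu=\nu(x)$. The vector $V(c)$ is bounded. By (6.1) and (6.7),
$$\partial_c\log P_2=\det\big(V'(c),V(c)\big)+O(L^{-1}\log^2L).$$

Let $\psi=\Gamma'/\Gamma$. Using $M(a,\zeta)=1+a\zeta+O(\zeta^2)$ and $\nu'=-\rho$, we find at $x=c$ that
$$\det(V',V)=\nu L+2\nu\chi'+\rho-2\nu\rho\,\psi(1+\nu).$$
Since $\chi'=\eta'+\rho\log L+\rho'/2\rho$, this becomes
$$\det(V',V)=\nu L+2\nu\rho\log L+\Big[2\nu\eta'(c)+\nu\frac{\rho'}\rho+\rho-2\nu\rho\,\psi(1+\nu)\Big].\tag{6.8}$$

We check that the bracket is $\partial_c\log C_2$. Recall that
$$\frac d{d\nu}\log G(1+\nu)=\tfrac12\log2\pi-\tfrac12-\nu+\nu\psi(1+\nu).$$
The three parts of $\log C_2$ have the following derivatives in $c$.

* The term $2\log G(1+\nu)-\nu\log2\pi$ gives $\rho\big(1+2\nu-2\nu\psi(1+\nu)\big)$.
* The double integral equals $\iint\rho(x)\rho(y)\log|x-y|\,dx\,dy-2\nu\mathcal I$, where $\mathcal I=\int_0^\infty\rho(c+s)\log s\,ds$. Its first term has derivative $-2\rho\mathcal I$, so the total is $-2\nu\mathcal I'$.
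* The term $-\int_c^\infty\rho(x)\log(\rho(x)/\rho(c))\,dx$ gives $\nu\rho'/\rho$.

By (6.4), $\eta'(c)=\rho-\mathcal I'$. So these three derivatives add up to the bracket in (6.8). Setting
$$\Delta(c)=\log P_2(c,L)-\log\big(C_2(c)L^{-\nu(c)^2}e^{-\kappa_2(c)L}\big),$$
we have proved
$$\Delta'(c)=O(L^{-1}\log^2L).\tag{6.9}$$

### Step 5. Integration

The variable $\sup_t(\mathcal A_2(t)-t^2)$ has distribution function $F_{\rm GOE}(4^{1/3}\,\cdot)$ [Jo, CQR]. Also $1-F_{\rm GOE}(s)\le e^{-\frac23s^{3/2}}$ for large $s$. By stationarity and a union bound, for large $c$,
$$1-P_2(c,L)\le\lceil L\rceil\,e^{-\frac43(c-1)^{3/2}}.$$
By (5.2), the quantities $\kappa_2$, $\nu$ and $\log C_2$ are $O(e^{-c^{3/2}})$ as $c\to\infty$. Hence $\Delta(c)=O(1/L)$ uniformly for $c\ge\log L$.

Fix a large $L$. The function $P_2(\cdot,L)$ is continuous and nondecreasing. By (6.9), $\log P_2$ is bounded on the part of $[c_0,\log L]$ where $P_2>0$. So $P_2$ does not vanish on this interval. Integrating (6.9) from $\log L$ down to $c$ gives $\Delta(c)=O(L^{-1}\log^3L)$ for all $c\ge c_0$. ∎

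**Proof of Corollary 3.** By (5.2), as $c\to\infty$,
$$\kappa_2(c)\sim\frac{e^{-\frac43c^{3/2}}}{4\pi\sqrt c},\qquad \nu(c)\sim2\sqrt c\,\kappa_2(c).$$
At $c=a_L+x/(2\sqrt{a_L})$ we therefore have $L\kappa_2\to e^{-x}$, $\nu^2\log L\to0$ and $C_2\to1$. The claim follows from the uniformity in Theorem 2. ∎
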